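\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\textup{id}}
\newcommand{\dr}{\textup{dr}}
\newcommand{\dn}{\dim_{\textup{nuc}}}
\newcommand{\her}{\textup{her}}
\newcommand{\Prim}{\textup{Prim}}
\newcommand{\ab}{\textup{ab}}
\newcommand{\nor}{\trianglelefteq}
\numberwithin{equation}{section}

\title[Exact decomposition rank for virtually nilpotent groups]{The exact decomposition rank for virtually nilpotent groups}
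\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for every countable virtually nilpotent group $G$, the decomposition rank and the nuclear dimension of $C^*(G)$ both equal the rank of $N/[N,N]$, where $N$ is any nilpotent subgroup of finite index. This replaces the upper bound $2\cdot h(G)!-1$ of Eckhardt, Gillaspy and McKenney by an exact value, which is at most the Hirsch length $h(G)$. For finitely generated $G$ we also obtain a formula for the C*-algebra generated by an arbitrary unitary representation, and hence for twisted group C*-algebras. The main tool is an estimate for the decomposition rank of a $C(X)$-algebra in which the dimension of $X$ does not appear.
\end{abstract}
\maketitle

\section{Introduction}
Decomposition rank \cite{KW} and nuclear dimension \cite{WZ10} extend covering dimension to nuclear C*-algebras, and finiteness of the latter is the regularity hypothesis of the Elliott classification program. For simple separable unital algebras these invariants take only the values $0$, $1$ and $\infty$ \cite{CETWW}. For group C*-algebras every value occurs, and one would like to know which feature of the group is being measured. Computing the exact value for amenable groups is part of \cite[Problem LXXXIV]{STW}.

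Eckhardt, Gillaspy and McKenney \cite{EGM}, extending \cite{Carrion,EM}, proved that $\dr(C^*(G))\leq 2\cdot h(G)!-1$ when $G$ is finitely generated and virtually nilpotent of Hirsch length $h(G)$. Our main result (Theorem \ref{thm:main}) is that for every countable virtually nilpotent group $G$,
\[
\dr(C^*(G))=\dn(C^*(G))=b(G),
\]
where $b(G)$ is the rank of the abelianization of any nilpotent subgroup of finite index. In other words, both dimensions equal the virtual first Betti number of $G$.

For the integer Heisenberg group the value is $2$, where the bound of \cite{EGM} is $11$. For the unitriangular group $UT(n,\Z)$ it is $n-1$; when $n=4$ this is $3$, against a bound of $1439$. For a free nilpotent group on $r$ generators it is $r$, whatever the nilpotency class. Thus the Hirsch length can be arbitrarily large while the decomposition rank stays equal to $2$.

The formula comes from a statement about all representations of a finitely generated virtually nilpotent group. Theorem \ref{thm:quotients} shows that if $C^*_\pi(G)$ is not AF, then its decomposition rank and nuclear dimension both equal the largest of $1$ and the dimensions of its spaces of $n$-dimensional irreducible representations, $n\geq1$.

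We now describe the closest earlier work. Eckhardt and Wu \cite{EW} proved that twisted C*-algebras of virtually polycyclic groups have finite nuclear dimension. Exact values have been found for finitely generated virtually \emph{abelian} groups. For these, Chan, Lippert, Moutzouris and Weld \cite{CLMW} showed that $\dn(C^*(G))=h(G)$, and Glebe, Karmakar and Moutzouris \cite{GKM} extended this to rational twists. The latter authors expected that equality fails for all other twists, and proved this for $\Z^r$; Corollary \ref{cor:twisted} confirms it in general. Both computations rest on Winter's formula for subhomogeneous algebras \cite{Winter04}, which does not apply once $G$ fails to be virtually abelian.

A second line of work concerns the drop in dimension caused by the Jiang--Su algebra $\JS$. Tikuisis and Winter \cite{TW} proved that $\dr(C(X)\otimes\JS)\leq 2$, and Elliott, Niu, Santiago and Tikuisis \cite{ENST} obtained the same bound for locally subhomogeneous $\JS$-stable algebras. A recent preprint of OpenAI \cite{OpenAI} gives $\dn(A\otimes\JS)\leq1$ for all separable nuclear $A$. These results do not apply to $C^*(G)$, which has a character and so is never $\JS$-stable, and we do not use them. We prove the dimension reduction that we need directly, for decomposition rank. As a by-product, the bound of \cite{TW} for $C(X)\otimes\JS$ improves to $1$.

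The paper is organized as follows. After the preliminaries of Section \ref{sec:prelim}, Section \ref{sec:structure} decomposes $C^*(G)$ over a quotient of a torus, as in \cite{EGM}, and proves the lower bound. The induction on Hirsch length that we use is also that of \cite{EM,EGM}, and we rely on their description of the simple quotients. The factorial in \cite{EGM} arises because each inductive step glues approximations of the fibers by a partition of unity, which multiplies the number of colors by $\dim X+1$. Our task is to glue without adding any colors.

Section \ref{sec:reduction} does this after tensoring with $\JS$. We use a positive contraction $\kappa\in\JS$ and its complement $1-\kappa$ as the weights of two colors, an idea due to \cite{SWW,BBSTWW} that also appears in \cite{OpenAI}. We combine it with an elementary path of matrices (Lemma \ref{lem:flip}), along which the weight $\kappa$ passes from one order zero map to another, orthogonal one. Section \ref{sec:gluing} then treats algebras that are not $\JS$-stable. There we show that over a $\JS$-stable fiber any two sufficiently fine approximations with $d+1$ colors are homotopic through approximations with $d+1$ colors. So it suffices to have enough $\JS$-stable fibers at which to make the transitions. In Section \ref{sec:main} we decompose $C^*(G)$ using the last term of a lower central series. All but countably many fibers are then $\JS$-stable, and the main theorem follows.

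\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and definitions}\label{sec:notation}
All groups whose C*-algebras we consider are countable and discrete. We write $u_g$ for the canonical unitaries of $C^*(G)$ and for their images in a quotient, and $C^*_\pi(G)$ for the C*-algebra generated by a unitary representation $\pi$. Tensor products of C*-algebras are spatial, and $\her(h)=\overline{hBh}$ for a positive element $h\in B$.

\subsubsection{} A finitely generated virtually nilpotent group $G$ has a torsion free nilpotent normal subgroup of finite index. Its subgroups are finitely generated, and $h(G)=h(K)+h(G/K)$ for $K\nor G$. See \cite{Segal}.

Write $N^{\ab}=N/[N,N]$. If $M$ is a subgroup of a nilpotent group $N$, then
\begin{equation}\label{eq:malcev}
M^{\ab}\otimes\Q\to N^{\ab}\otimes\Q\quad\text{is bijective whenever it is surjective.}
\end{equation}
Indeed, rationalization of nilpotent groups is exact \cite[Chapter I]{HMR}, so the rational Mal'cev Lie algebra of $M$ is a subalgebra of that of $N$. The spaces in \eqref{eq:malcev} are the abelianizations of these Lie algebras, and no proper subalgebra of a nilpotent Lie algebra maps onto its abelianization.

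\begin{definition}
Let $G$ have a nilpotent subgroup $N$ of finite index. The \textbf{virtual first Betti number} of $G$ is
\[ b(G)=\dim_\Q(N^{\ab}\otimes\Q)\in\{0,1,\dots,\infty\}.\]
\end{definition}
By \eqref{eq:malcev} this does not depend on $N$. We have $b(G/K)\leq b(G)$, with equality if $K$ is finite. For finitely generated $G$ we have $b(G)\leq h(G)$, with equality exactly when $G$ is virtually abelian, and $b(G)=0$ only if $G$ is finite.

\subsubsection{} Let $X$ be compact and metrizable. In this paper a \textbf{$C(X)$-algebra} is a separable unital C*-algebra $A$ with a unital $*$-homomorphism from $C(X)$ to its center. The \textbf{fiber} at $x$ is $A_x=A/C_0(X\setminus\{x\})A$, with quotient map $\pi_x\colon a\mapsto a_x$. Fibers may be zero, and we regard the zero algebra as $\JS$-stable. The function $x\mapsto\|a_x\|$ is upper semicontinuous, its maximum is $\|a\|$, and $(A\otimes\JS)_x=A_x\otimes\JS$; see \cite[Section 1]{HRW}.

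If $X$ is finite dimensional, then it embeds in a cube $[0,1]^k$, and $A$ becomes a $C([0,1]^k)$-algebra with zero fibers outside $X$. The first coordinate then makes $A$ a $C([0,1])$-algebra. Its fiber at $t$ is a $C([0,1]^{k-1})$-algebra with fibers $A_{(t,y)}$, which we call the \textbf{slice} at $t$.

\subsection{Decomposition rank and $\JS$-stability}\label{sec:drZ}
An \textbf{order zero map} will always mean a completely positive contractive (c.p.c.) map that preserves orthogonality of positive elements. By definition \cite{KW}, $\dr(A)\leq d$ if $\id_A$ is a point-norm limit of compositions of c.p.c.\ maps $A\to F_0\oplus\dots\oplus F_d\to A$, where each $F_j$ is finite dimensional and the second map has order zero on each $F_j$.

We use the following facts from \cite{KW,WZ10}. One has $\dn(A)\leq\dr(A)$. Upper bounds on either invariant pass to quotients, matrix algebras, finite direct sums and inductive limits. For separable $A$, either invariant is zero exactly when $A$ is AF. Let $\Prim_n(A)$ be the space of kernels of $n$-dimensional irreducible representations, and put $\dim\emptyset=-1$. By \cite{Winter04} (see also \cite{CLMW}), every nonzero separable subhomogeneous algebra satisfies
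\begin{equation}\label{eq:subhom}
\dr(A)=\dn(A)=\max_n\dim\Prim_n(A).
\end{equation}

The Jiang--Su algebra $\JS$ is simple and unital, with a unique trace $\tau$. It has decomposition rank one, stable rank one and strict comparison, and $\JS\otimes\JS\cong\JS$ \cite{JS,Rordam}. If $B$ is separable, unital and $\JS$-stable, there are unital $*$-homomorphisms
\begin{equation}\label{eq:absorb}
\beta_n\colon B\otimes\JS\to B\quad\text{with}\quad\beta_n(x\otimes1)\to x\quad(x\in B);
\end{equation}
see \cite{JS,ToW}. For each $n$ there is an order zero map $\theta_n\colon M_n\to\JS$ such that $1-\theta_n(1)$ is Cuntz below $\theta_n(e_{11})$ \cite[Proposition 5.1]{RW}. In particular,
\begin{equation}\label{eq:theta}
\tau(\theta_n(1))\geq1-1/n.
\end{equation}

\begin{theorem}[Hirshberg, R{\o}rdam and Winter {\cite[Theorem 4.6]{HRW}}]\label{thm:HRW}
If $X$ is finite dimensional, then a $C(X)$-algebra whose fibers are all $\JS$-stable is $\JS$-stable.
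\end{theorem}

Call a positive contraction $\kappa\in\JS$ \textbf{Lebesgue} if $\tau(f(\kappa))=\int_0^1f(t)\,dt$ for all $f\in C([0,1])$. Such elements exist \cite[Theorem 2.1]{Rordam}, and $1-\kappa$ is Lebesgue whenever $\kappa$ is.

\begin{lemma}\label{lem:lebesgue}
Let $\kappa$ be Lebesgue, and let $c_n\in\JS$ be positive contractions such that $\tau(c_n^k)\to1/(k+1)$ for each $k\geq1$. Then there are unitaries $v_n\in\JS$ with $v_nc_nv_n^*\to\kappa$.
\end{lemma}
\begin{proof}
We use the following theorem of Ciuperca and Elliott \cite{CE}; see also \cite[Theorem 1]{RS}. Let $x,y$ be positive contractions in a unital C*-algebra of stable rank one, and suppose that $(x-t-r)_+\precsim(y-t)_+$ and $(y-t-r)_+\precsim(x-t)_+$ for all $t\geq0$. Then the unitary orbits of $x$ and $y$ are at distance at most $8r$.

The spectral measures $\mu_n$ of $c_n$ converge weakly to Lebesgue measure, so
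\[\delta_n=\sup_{0\leq t\leq1}|\mu_n((t,1])-(1-t)|\longrightarrow0.\]
Let $r>\delta_n$. If $t+r<1$, then $\mu_n((t+r,1])<1-t$ and $1-t-r<\mu_n((t,1])$, so strict comparison gives both subequivalences for $c_n$ and $\kappa$. If $t+r\geq1$ they are trivial.
\end{proof}

\subsection{Representation theory facts}
We need three known results. The numbering in \cite{EGM} is that of the preprint.

\begin{theorem}\label{thm:known}
Let $G$ be finitely generated and virtually nilpotent.
\begin{enumerate}
\item Every simple quotient of $C^*(G)$ has decomposition rank at most one, and is either a matrix algebra or $\JS$-stable.
\item Let $N\nor G$ be torsion free, nilpotent and of finite index, and let $\gamma$ be a faithful $G$-invariant character of the center $Z(N)$. Then the quotient of $C^*(G)$ by the relations $u_z=\gamma(z)1$, $z\in Z(N)$, is a finite direct sum of simple C*-algebras.
\item If $G$ is virtually abelian, then $C^*(G)$ is subhomogeneous and $\dr(C^*(G))=h(G)$.
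\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is \cite[Theorem 6.2]{EGM} together with \cite{Winter12}. In (2), the relations generate a maximal ideal $J$ of $C^*(N)$, by \cite[Lemma 2.3]{EM} and \cite[Theorem 2.3 and Section 3.1]{EGM}. Hence $J=\ker(\pi)\cap C^*(N)$ for any irreducible representation $\pi$ of the quotient in question, and \cite[Lemma 3.6 and Proposition 4.4]{EGM} give the conclusion. For (3), subhomogeneity follows from the embedding in \cite[Section 3.2]{EGM}, and the value from \cite{CLMW} and \eqref{eq:subhom}.
\end{proof}

\subsection{Order zero maps}
The letters $E$ and $F$ will denote finite dimensional C*-algebras. By \cite{WZ09}, an order zero map $\phi\colon F\to B$ has the form $\phi(z)=\phi(1)\pi(z)$, where $\pi\colon F\to B^{**}$ is a $*$-homomorphism commuting with $\phi(1)$. Equivalently, $\phi$ comes from a $*$-homomorphism $C_0((0,1])\otimes F\to B$. This cone is projective \cite{Loring}, so order zero maps on $F$ lift along surjections. Here are two standard consequences.

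\begin{lemma}\label{lem:stable}
Given $F$ and $\eps>0$, there is $\delta>0$ such that the following hold for every C*-algebra $B$ and every order zero map $\phi\colon F\to B$.
\begin{enumerate}
\item Any order zero map $\phi'\colon F\to B$ with $\|\phi-\phi'\|\leq\delta$ is joined to $\phi$ by a continuous path of order zero maps that stays within $\eps$ of $\phi$.
\item If $w\in B$ is a positive contraction with $\|[w,\phi(z)]\|\leq\delta\|z\|$ for all $z$, then there is an order zero map $\phi'\colon F\to\her(w)$ with $\|\phi'-w\phi(\cdot)\|\leq\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case suppose that there are counterexamples in algebras $B_n$ with $\delta=1/n$.

(1) Evaluation at the endpoints maps the C*-algebra of bounded sequences $f_n\in C([0,1],B_n)$ with $\sup_r\|f_n(r)-f_n(0)\|\to0$ onto that of bounded sequences $(x_n,x_n')\in B_n\oplus B_n$ with $\|x_n-x_n'\|\to0$. An order zero lift of $(\phi_n,\phi_n')_n$ gives the required path for large $n$, a contradiction.

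(2) The maps $w_n^{1/2}\phi_n(\cdot)w_n^{1/2}$ induce an order zero map into $\prod\her(w_n)/\bigoplus\her(w_n)$. An order zero lift again gives a contradiction.
\end{proof}

It is important that the next estimate does not depend on $F$. The proof is that of \cite[Lemma 2.2]{KR} and \cite[Proposition 1]{RS}.

\begin{lemma}\label{lem:move}
Let $\phi\colon F\to B$ have order zero, let $0<\delta\leq1$, and let $h\in B$ be a positive contraction with $\|\phi(1)-h\|\leq\delta$. Then there is an order zero map $\phi'\colon F\to\her(h)$ with $\|\phi'-\phi\|\leq12\sqrt\delta$.
\end{lemma}
\begin{proof}
Write $\phi=k\pi(\cdot)$ with $k=\phi(1)$. Put $k_0=(k-2\delta)_+$ and $x=h^{1/2}k_0^{1/2}$, with polar decomposition $x=v|x|$ in $B^{**}$. We have $x^*x\geq k_0(k-\delta)\geq\delta k_0$, so the order zero map $k_0\pi(\cdot)$ takes values in $\her(x^*x)$. Conjugation by $v$ is an isomorphism from $\her(x^*x)$ onto $\her(xx^*)\subseteq\her(h)$. Set $\phi'=vk_0\pi(\cdot)v^*$.

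The inequality $\|y^{1/2}-z^{1/2}\|\leq\|y-z\|^{1/2}$ for positive $y,z$ gives $\|x-k\|\leq3\sqrt\delta$. Since $\|x^*x-k^2\|\leq3\delta$, it also gives $\||x|-k\|\leq2\sqrt\delta$. Hence $\|vk-k\|\leq5\sqrt\delta$. As $k$ commutes with $\pi$, we get $\|v\phi(\cdot)v^*-\phi\|\leq10\sqrt\delta$. Replacing $k$ by $k_0$ costs at most $2\delta$.
\end{proof}

We will use functional calculus with coefficients in a unital C*-algebra $D$. For a positive contraction $h$ in a unital C*-algebra $B$, let $g\mapsto g(h)$ be the $*$-homomorphism $C([0,1],D)\to B\otimes D$ sending $f\otimes y$ to $f(h)\otimes y$. Similarly, an order zero map $\phi\colon F\to B$ induces a $*$-homomorphism $C_0((0,1],D)\otimes F\to B\otimes D$, and we write $g(\phi)(z)$ for the image of $g\otimes z$. If $g$ is a positive contraction with $g(0)=0$, then $g(\phi)$ has order zero and $g(\phi)(1)=g(\phi(1))$.

\subsection{Approximations and their colors}
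A \textbf{test set} in a unital C*-algebra is a finite set of self-adjoint contractions that contains $1$.

\begin{definition}
Let $\iota\colon A\to B$ be a unital $*$-homomorphism, $\mF\subseteq A$ a test set and $\eps>0$. A \textbf{color} is a triple $(F,\psi,\phi)$, where $\psi\colon A\to F$ is c.p.c.\ and $\phi\colon F\to B$ has order zero. It is an \textbf{$(\mF,\eps)$-model} of a positive contraction $h\in B$ if
\[\|\phi(1)-h\|\leq\eps\quad\text{and}\quad\|\phi\psi(a)-h\iota(a)\|\leq\eps\quad(a\in\mF).\]
The \textbf{error} on $\mF$ of a family of colors $(F_j,\psi_j,\phi_j)_{j=0}^d$ is the largest of the numbers
\[\Big\|\sum_j\phi_j(1)-1\Big\|\quad\text{and}\quad\Big\|\sum_j\phi_j\psi_j(a)-\iota(a)\Big\|\quad(a\in\mF).\]
The family is an \textbf{$(\mF,\eps)$-approximation} of $\iota$ if its error is less than $\eps$.
\end{definition}
For colors with values in $B\otimes D$, the homomorphism is understood to be $a\mapsto\iota(a)\otimes1$. When $B=A$ we take $\iota=\id_A$.

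\begin{lemma}[cf.\ {\cite[Section 3]{KW}}]\label{lem:weights}
Let $A$ be unital.
\begin{enumerate}
\item $\dr(A)\leq d$ if and only if $\id_A$ has an $(\mF,\eps)$-approximation with $d+1$ colors for every $\mF$ and $\eps$.
\item Given $\mF$ and $\eps$, there are a test set $\mG\supseteq\mF$ and $\delta>0$ with the following property. In any $(\mG,\delta)$-approximation of any $\iota$, the $j$th color is an $(\mF,\eps)$-model of $h_j=\phi_j(1)$, and $\|[h_j,\iota(a)]\|\leq2\eps$ for $a\in\mF$.
\end{enumerate}
\end{lemma}
\begin{proof}
For one direction of (1), note that $\phi\psi(1)\leq\phi(1)\leq1$ when $\phi$ and $\psi$ are c.p.c. For the other, divide the $\phi_j$ by $1+\eps$.

For (2), let $\mG=\mF\cup\{a^2:a\in\mF\}$. The maps $\psi=\bigoplus\psi_j$ and $\phi=(1+\delta)^{-1}\sum\phi_j$ are c.p.c., and $\phi\psi$ is within $2\delta$ of $\iota$ on $\mG$. For $a\in\mF$ we have
\[0\leq\phi(\psi(a)^2)-\phi\psi(a)^2\leq\phi\psi(a^2)-\phi\psi(a)^2\leq6\delta.\]
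Stinespring's theorem gives $\|\phi(xy)-\phi(x)\phi(y)\|\leq\|x\|\,\|\phi(y^*y)-\phi(y)^*\phi(y)\|^{1/2}$. Taking $x=1_{F_j}$ and $y=\psi(a)$, we obtain
\[\|\phi_j\psi_j(a)-h_j\iota(a)\|\leq(1+\delta)(\sqrt{6\delta}+2\delta),\]
which is at most $\eps$ for small $\delta$. The commutator estimate follows because $\phi_j\psi_j(a)$ is self-adjoint.
\end{proof}

\begin{lemma}\label{lem:calculus}
Let $g\in C_0((0,1],D)$ be a positive contraction and let $\eps>0$. There is $\delta>0$, depending only on $g$ and $\eps$, such that if $(F,\psi,\phi)$ is an $(\mF,\delta)$-model of $h$, then $(F,\psi,g(\phi))$ is an $(\mF,\eps)$-model of $g(h)$.
\end{lemma}
\begin{proof}
Choose $g_0(t)=\sum_{k=1}^mt^ky_k$, with $y_k\in D$, within $\eps/3$ of $g$. Then $g_0(\phi)(z)=\sum_k\phi(1)^{k-1}\phi(z)\otimes y_k$. We have $\|\phi(1)^k-h^k\|\leq k\delta$, and $\|\phi(1)^{k-1}\phi\psi(a)-h^k\iota(a)\|\leq k\delta$ for $a\in\mF$. So it suffices that $\delta\sum_kk\|y_k\|\leq\eps/3$.
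\end{proof}

\section{The structure of $C^*(G)$}\label{sec:structure}
\subsection{Fibers}
The following is a variant of \cite[Propositions 3.2 and 3.3]{EGM}.

\begin{lemma}\label{lem:fibers}
Let $G$ be finitely generated, and let $N\nor G$ be torsion free, nilpotent and of finite index. Let $L\leq Z(N)$ be normal in $G$. Then $X=\widehat L/G$ is a finite dimensional compact metrizable space, and every quotient $A$ of $C^*(G)$ is a $C(X)$-algebra. If $\gamma\in\widehat L$ has stabilizer $H$, then $N\leq H$ and
\[A_{[\gamma]}\cong M_{[G:H]}(B),\]
where $B$ is a quotient of $C^*(H)$ in which $u_z=\gamma(z)1$ for $z\in L$. If $\gamma^m=1$, then $u_z^m=1$ in $A_{[\gamma]}$ for all $z\in L$.
\end{lemma}
\begin{proof}
The space $X$ is the quotient of a torus by an action of the finite group $G/N$. The algebra $C(X)$ of invariant elements of $C(\widehat L)=C^*(L)$ is central in $C^*(G)$. The map $C(\widehat L)\to A_{[\gamma]}$ factors through the functions on the finite orbit $[\gamma]$. So there are projections $e_\xi\in A_{[\gamma]}$, for $\xi\in[\gamma]$, that sum to $1$ and satisfy $u_z=\sum_\xi\xi(z)e_\xi$ for $z\in L$. This proves the last assertion.

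The unitaries $u_g$ permute these projections transitively, so $A_{[\gamma]}\cong M_{[G:H]}(B)$ with $B=e_\gamma A_{[\gamma]}e_\gamma$. Since $e_\gamma u_ge_\gamma=0$ for $g\notin H$, the representation $g\mapsto e_\gamma u_g$ of $H$ generates $B$.
\end{proof}

\subsection{A homogeneous quotient}
For finitely generated groups, the lower bound can be read off from \cite{CLMW,GKM} by passing to a virtually abelian quotient. We give a proof, likewise by induced representations, that does not need finite generation. The subgroup $\Lambda$ is only needed for twisted algebras.

\begin{proposition}\label{prop:lower}
Let $N\nor G$ be nilpotent and of finite index. Let $\Lambda\leq G$ be a finite central subgroup with $\Lambda\cap N=\{e\}$, and let $\lambda\in\widehat\Lambda$. Let $A$ be the quotient of $C^*(G)$ by the relations $u_z=\lambda(z)1$, $z\in\Lambda$. Then $\dn(A)\geq b(G)$.
\end{proposition}
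\begin{proof}
Dividing $G$ by the preimage in $N$ of the torsion subgroup of $N^{\ab}$, we may assume that $N$ is torsion free abelian of rank $b(G)$. Let $H$ be the centralizer of $N$. Each nontrivial element of $G/H$ fixes only a proper closed subgroup of the connected group $\widehat N$, and such a subgroup is nowhere dense. Hence some $\gamma\in\widehat N$ has stabilizer exactly $H$. The subgroup $N\times\Lambda$ is central and of finite index in $H$, so there is a finite dimensional irreducible representation $\rho$ of $H$ in which it acts by $\gamma\times\lambda$.

By Schur's theorem $[H,H]$ is finite, so $N\to H^{\ab}$ is injective with finite cokernel. Therefore the dual $T$ of $H^{\ab}$ has dimension $b(G)$, and the restriction map $T\to\widehat N$ has finite kernel. Choose a compact neighborhood $Y$ of $1\in T$, so small that its elements are trivial on $\Lambda$ and the map
\begin{equation}\label{eq:inj}
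Y\times G/H\to\widehat N,\qquad(\chi,gH)\mapsto g\cdot(\gamma\,\chi|_N),
\end{equation}
is injective. Finitely many translates of $Y$ cover $T$, so $\dim Y=b(G)$.

After a choice of coset representatives, the representations $\textup{Ind}_H^G(\chi\rho)$, $\chi\in Y$, define a $*$-homomorphism $A\to C(Y,M_n)$ with $n=[G:H]\dim\rho$. By injectivity of \eqref{eq:inj} and Tietze's theorem, the image of $C^*(N)$ contains $C(Y)1$ and the projections onto the $[G:H]$ blocks. The block of the trivial coset is irreducible under $H$, and $G$ permutes the blocks transitively. So each of these representations is irreducible, and a partition of unity shows that $A\to C(Y,M_n)$ is onto. Now apply \eqref{eq:subhom}.
\end{proof}

\section{Decomposition rank of $\JS$-stable $C(X)$-algebras}\label{sec:reduction}
In this section we show that the condition $\dr(A\otimes\JS)\leq1$ passes from the fibers to the whole algebra (Theorem \ref{thm:reduction}). We begin with a calculation in matrices: if the eigenvalues are closely spaced all the way down to zero, one can reverse the sign of a matrix while hardly moving its absolute value.

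\begin{lemma}\label{lem:flip}
Let $\Delta_n=\textup{diag}(1/n,2/n,\dots,1)\in M_n$. There is a continuous path $(y(s))_{s\in[0,1]}$ of self-adjoint contractions from $-\Delta_n$ to $\Delta_n$ such that $\||y(s)|-\Delta_n\|\leq1/n$ for all $s$.
\end{lemma}
\begin{proof}
Let $S$ be the set of self-adjoint contractions $y$ with $\||y|-\Delta_n\|\leq1/n$. It contains every matrix $\textup{diag}(\pm1/n,\pm2/n,\dots,\pm1)$. We can reverse the first sign within $S$ by moving the first entry linearly through zero.

We can also interchange the signs in positions $j$ and $j+1$ within $S$. First shrink the modulus of entry $j+1$ to $j/n$. Next conjugate by the rotations of the corresponding coordinate plane through the angles from $0$ to $\pi/2$. The absolute value is scalar on this plane, so it does not change. Finally restore the modulus of entry $j+1$. These two moves connect all choices of signs.
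\end{proof}

\begin{lemma}\label{lem:split}
Let $\kappa\in\JS$ be Lebesgue and let $\eta>0$. There are an isomorphism $\Theta\colon\JS\otimes\JS\to\JS$, an element $c=f(\kappa)$ with $f\in C_0((0,1])$ a positive contraction, and positive contractions $p,q\in C([0,1],\JS)$ such that
\[pq=0,\qquad p(0)=q(1)=0,\qquad p(1)=q(0),\]
and
\[\big\|\Theta\big(c\otimes(p(s)+q(s))\big)-\kappa\big\|\leq\eta\qquad(s\in[0,1]).\]
\end{lemma}
\begin{proof}
Let $f_n(t)=\min\{nt,1\}$, take $\theta_n$ as in \eqref{eq:theta}, and put $x_n=f_n(\kappa)\otimes\theta_n(\Delta_n)$. The composition of an order zero map with a trace is tracial \cite{WZ09}. So for $k\geq1$, with $\textup{tr}$ the normalized trace on $M_n$,
\[(\tau\otimes\tau)(x_n^k)=\tau(f_n(\kappa)^k)\,\tau(\theta_n(1)^k)\,\textup{tr}(\Delta_n^k)\longrightarrow\frac1{k+1}.\]
Any isomorphism $\JS\otimes\JS\to\JS$ preserves the trace. By Lemma \ref{lem:lebesgue} we can therefore find $n\geq2/\eta$ and an isomorphism $\Theta$ with $\|\Theta(x_n)-\kappa\|\leq\eta/2$. With $y$ as in Lemma \ref{lem:flip}, set
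\[c=f_n(\kappa),\qquad p(s)=\theta_n(y(s)_+),\qquad q(s)=\theta_n(y(s)_-).\]
The stated relations hold, and $p(s)+q(s)=\theta_n(|y(s)|)$ is within $1/n$ of $\theta_n(\Delta_n)$.
\end{proof}

\begin{proposition}\label{prop:model}
Let $A$ be separable and unital with $\dr(A\otimes\JS)\leq1$. Let $\kappa$ be Lebesgue and let $f\in C_0((0,1])$ be a positive contraction. Then $1\otimes f(\kappa)\in A\otimes\JS$ has an $(\mF,\eps)$-model for every test set $\mF\subseteq A$ and every $\eps>0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:calculus} with $D=\C$, it is enough to treat $1\otimes\kappa$. Fix $0<\eta<1$ and take $\Theta,c,p,q$ from Lemma \ref{lem:split}. Put
\[P(s)=\Theta(c\otimes p(s)),\qquad Q(s)=\Theta(c\otimes q(s)),\qquad\check Q(s)=Q(1-s).\]
Then $PQ=0$ and $P(0)=\check Q(0)=0$.

Let $B=A\otimes\JS$ and $\delta>0$. Apply Lemma \ref{lem:weights} to $B$ and restrict the maps $\psi_j$ to $A$. This gives colors $(F_0,\psi_0,\phi_0)$ and $(F_1,\psi_1,\phi_1)$ that are $(\mF,\delta)$-models of $h=\phi_0(1)$ and of $1-h$, respectively. By Lemma \ref{lem:calculus} we may take $\delta$ so small that $(F_0,\psi_0,P(\phi_0))$ is an $(\mF,\eta)$-model of $P(h)$ and $(F_1,\psi_1,\check Q(\phi_1))$ is an $(\mF,\eta^2/144)$-model of $\check Q(1-h)=Q(h)$.

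The map $P(\phi_0)$ takes values in $\her(P(h))$. By Lemma \ref{lem:move}, there is an order zero map into $\her(Q(h))$ within $\eta$ of $\check Q(\phi_1)$. Since $P(h)Q(h)=0$, these two maps add up to an order zero map $F_0\oplus F_1\to B\otimes\JS$. Together with $\psi_0\oplus\psi_1$, it is an $(\mF,3\eta)$-model of $(P+Q)(h)$, and hence an $(\mF,4\eta)$-model of $1_A\otimes1_\JS\otimes\kappa$.

Finally, Lemma \ref{lem:lebesgue} provides an isomorphism $\JS\otimes\JS\to\JS$ that carries $1\otimes\kappa$ to within $\eta$ of $\kappa$. Applying it yields an $(\mF,5\eta)$-model of $1_A\otimes\kappa$.
\end{proof}

\begin{theorem}\label{thm:reduction}
Let $X$ be finite dimensional, and let $A$ be a $C(X)$-algebra with $\dr(A_x\otimes\JS)\leq1$ for all $x\in X$. Then $\dr(A\otimes\JS)\leq1$.
\end{theorem}
\begin{proof}
By embedding $X$ in $[0,1]^k$ and applying induction on $k$ to the slices, we reduce to $X=[0,1]$. Replacing $A$ by $A\otimes\JS$, we may assume that $A$ is $\JS$-stable. Fix a test set $\mF$ and $\eta>0$. We claim that $1\otimes\kappa$ has an $(\mF,3\eta)$-model in $A\otimes\JS$ for each Lebesgue $\kappa$.

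Take $\Theta,c,p,q$ from Lemma \ref{lem:split}. For each $t$, Proposition \ref{prop:model} gives a $(\pi_t(\mF),\eta/2)$-model of $1\otimes c$ in $A_t\otimes\JS$. Precompose its first map with $\pi_t$, and lift its order zero map to $A\otimes\JS$. By upper semicontinuity, the resulting color induces an $(\mF,\eta)$-model of $1\otimes c$ in $A_s\otimes\JS$ for all $s$ near $t$. By compactness there are points $0=t_0<\dots<t_m=1$ and colors $(E_l,\rho_l,\chi_l)$, $1\leq l\leq m$, such that the $l$th color has this property on a neighborhood $U_l$ of $[t_{l-1},t_l]$.

For $0<l<m$ choose pairwise disjoint closed intervals $J_l\subseteq U_l\cap U_{l+1}\cap(0,1)$ with $t_l$ in the interior of $J_l$. Define $w_l\in C([0,1],\JS)$ as follows. On $J_{l-1}$ it runs affinely through the path $p$, and on $J_l$ it runs affinely through $q$, whenever these intervals are defined. It equals $p(1)=q(0)$ on the rest of $[t_{l-1},t_l]$ and vanishes elsewhere. Then the $w_l$ are pairwise orthogonal and $w_l$ is supported in $U_l$. At each point at most two of them are nonzero, and their sum is $p(r)+q(r)$ for some $r$.

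Using the central action of $C([0,1])$, regard $w_l$ as an element of the first and third factors of $A\otimes\JS\otimes\JS$. It commutes with $A\otimes\JS\otimes1$, so
\[\chi\colon\bigoplus_lE_l\to A\otimes\JS\otimes\JS,\qquad\chi(z_1,\dots,z_m)=\sum_l(\chi_l(z_l)\otimes1)w_l,\]
has order zero. Computing norms fiber by fiber, we see that $(\bigoplus E_l,\bigoplus\rho_l,\chi)$ is an $(\mF,2\eta)$-model of $(1\otimes c\otimes1)\sum_lw_l$. Applying $\id_A\otimes\Theta$ proves the claim.

The models for $\kappa$ and $1-\kappa$ are two colors with total error at most $6\eta$. Composing with a suitable map from \eqref{eq:absorb} gives an $(\mF,7\eta)$-approximation of $\id_A$ with two colors. By Lemma \ref{lem:weights}, $\dr(A)\leq1$.
\end{proof}

In particular $\dr(C(X)\otimes\JS)\leq1$ for finite dimensional $X$. By taking inductive limits, the same holds for every compact metrizable $X$.

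\section{Decomposition rank of $C(X)$-algebras with many $\JS$-stable fibers}\label{sec:gluing}
We now bound $\dr(A)$ itself, allowing some fibers that are not $\JS$-stable. The main step is Proposition \ref{prop:homotopy}.

\begin{definition}
Two approximations $(F_j,\psi_j,\phi_j)_{j=0}^d$ and $(F'_j,\psi'_j,\phi'_j)_{j=0}^d$ of $\iota\colon A\to B$ are \textbf{$(\mF,\eps)$-homotopic} if there are c.p.c.\ maps $\rho_j\colon A\to E_j$ and continuous paths of order zero maps
\[F_j\oplus E_j\oplus F_j'\to B\]
from $\phi_j\oplus0\oplus0$ to $0\oplus0\oplus\phi_j'$ which, together with the maps $\psi_j\oplus\rho_j\oplus\psi_j'$, form an $(\mF,\eps)$-approximation of $\iota$ at every time.
\end{definition}

\begin{proposition}\label{prop:homotopy}
Let $A$ be separable and unital with $\dr(A\otimes\JS)\leq1$, and let $d\geq1$. For every test set $\mF$ and $\eps>0$ there are a test set $\mG\supseteq\mF$ and $0<\delta\leq\eps$ with the following property. If $B$ is separable and $\JS$-stable and $\iota\colon A\to B$ is a unital $*$-homomorphism, then any two $(\mG,\delta)$-approximations of $\iota$ with $d+1$ colors are $(\mF,\eps)$-homotopic.
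\end{proposition}
\begin{proof}
Working in $B\otimes\JS$, we will deform every sufficiently fine approximation to a single reference approximation. The reference is chosen first, so that the elements $\phi_j(1)$ of the finer approximation almost commute with it. Put $\eta=\eps/(8(d+1))$.

\medskip\noindent\textbf{The reference approximation.}
Fix a Lebesgue $\kappa$. Set $\kappa_0=\kappa$, $\kappa_1=1-\kappa$, and $\kappa_j=0$ for $2\leq j\leq d$. For $j=0,1$ apply Lemma \ref{lem:split} to $\kappa_j$ and $\eta$ to obtain $\Theta_j,c_j,p_j,q_j$. Then use Proposition \ref{prop:model} to choose an $(\mF,\eta)$-model $(E_j,\rho_j,\chi_j)$ of $1\otimes c_j$ in $A\otimes\JS$. For $j\geq2$ let $\Theta_j=\Theta_0$, and let $c_j,p_j,q_j$ and the color $(E_j,\rho_j,\chi_j)$ be zero.

For $t,r\in[0,1]$ let $s=s(t,r)=\min\{(1-r)t/\eta,1\}$, and define positive contractions in $\JS\otimes\JS$ by
\[g_j(t,r)=\big((1-r)t-\eta\big)_+1+r\,c_j\otimes p_j(s),\qquad w_j(t,r)=r\,1\otimes q_j(s).\]
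If $(1-r)t\geq\eta$, then $s=1$ and $w_j(t,r)=0$. Otherwise the first term of $g_j(t,r)$ vanishes. Since $p_jq_j=0$, in both cases we have
\begin{equation}\label{eq:orth}
g_j(t,r)w_j(t,r)=0.
\end{equation}
Lemma \ref{lem:split} also gives
\begin{equation}\label{eq:total}
\Big\|\Theta_j\big(g_j(t,r)+w_j(t,r)(c_j\otimes1)\big)-\big((1-r)t1+r\kappa_j\big)\Big\|\leq2\eta,
\end{equation}
and the boundary values are
\begin{equation}\label{eq:boundary}
\begin{gathered}
g_j(0,r)=g_j(t,1)=0,\qquad g_j(t,0)=(t-\eta)_+1,\\
w_j(t,0)=0,\qquad w_j(t,1)=1\otimes q_j(0).
\end{gathered}
\end{equation}
We regard $g_j$ and $w_j$ as functions of $t$ with values in $D=C([0,1],\JS\otimes\JS)$, the variable of $D$ being $r$.

\medskip\noindent\textbf{The choice of $\mG$ and $\delta$.}
By Lemma \ref{lem:stable}(1), choose $0<\eta'\leq\eta$ such that any two order zero maps on $E_j$ at distance at most $\eta'$ are joined by a path within $\eta$ of the first. Then choose $\eta''>0$ as in Lemma \ref{lem:stable}(2) for the algebras $E_j$ and the tolerance $\eta'$. Given $\iota\colon A\to B$, define
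\[\bar\chi_j\colon E_j\to B\otimes D=C([0,1],B\otimes\JS\otimes\JS),\qquad\bar\chi_j(z)=(\iota\otimes\id)(\chi_j(z))\otimes1,\]
which is constant in $r$. We claim that there are $\mG\supseteq\mF$ and $0<\delta\leq\eta$, independent of $B$ and $\iota$, such that every $(\mG,\delta)$-approximation $(F_j,\psi_j,\phi_j)_j$ of $\iota$ satisfies the following, with $h_j=\phi_j(1)$:
\begin{enumerate}
\item[(a)] $(F_j,\psi_j,g_j(\phi_j))$ is an $(\mF,\eta)$-model of $g_j(h_j)$;
\item[(b)] $\|[w_j(h_j),\bar\chi_j(z)]\|\leq\eta''\|z\|$ for $z\in E_j$.
\end{enumerate}
Condition (a) can be arranged by Lemmas \ref{lem:weights}(2) and \ref{lem:calculus}. For (b), approximate $w_j$ by a polynomial $\sum_kt^ky_k$ with $y_k\in C([0,1],1\otimes\JS)$. For $z$ in a basis of $E_j$, approximate $\chi_j(z)$ by a finite sum $\sum_ia_i\otimes x_i$ in which the $a_i$ are self-adjoint contractions. These choices do not involve $B$ or $\iota$. Since $y_k$ commutes with $x_i\otimes1$, condition (b) holds once the finitely many commutators $[h_j,\iota(a_i)]$ are small enough. Lemma \ref{lem:weights}(2) ensures this, proving the claim.

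\medskip\noindent\textbf{The deformation in $B\otimes\JS$.}
Fix a $(\mG,\delta)$-approximation as above. By (b) there are order zero maps
\[\chi_j'\colon E_j\to\her(w_j(h_j))\subseteq B\otimes D\quad\text{with}\quad\|\chi_j'-w_j(h_j)\bar\chi_j(\cdot)\|\leq\eta'.\]
Then $(E_j,\rho_j,\chi_j')$ is an $(\mF,2\eta)$-model of $w_j(h_j)(1\otimes c_j\otimes1)$. By \eqref{eq:orth}, the range of $\chi_j'$ is orthogonal to that of $g_j(\phi_j)$. Hence
\[\Phi_{j,r}(x,z)=(\id_B\otimes\Theta_j)\big(g_j(\phi_j)(x)(r)+\chi_j'(z)(r)\big)\]
defines a continuous path of order zero maps $F_j\oplus E_j\to B\otimes\JS$. By (a) and \eqref{eq:total}, the color $(F_j\oplus E_j,\psi_j\oplus\rho_j,\Phi_{j,r})$ is an $(\mF,5\eta)$-model of
\[(1-r)\,h_j\otimes1+r\,1\otimes\kappa_j.\]
The sum of these elements over $j$ is within $\delta$ of $1$. So for every $r$ the error on $\mF$ is at most $5(d+1)\eta+\eta$.

We now examine the endpoints, using \eqref{eq:boundary}. Every element of $\her(w_j(h_j))$ vanishes at $r=0$, so $\Phi_{j,0}=((\phi_j-\eta)_+\otimes1)\oplus0$. The maps $(\phi_j-\lambda)_+$, $0\leq\lambda\leq\eta$, join this to $(\phi_j\otimes1)\oplus0$. At $r=1$, the map $\Phi_{j,1}$ vanishes on $F_j$, and on $E_j$ it is within $\eta'$ of the order zero map
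\[\omega_j(z)=(\iota\otimes\Theta_j)\big(\chi_j(z)\otimes q_j(0)\big).\]
By the choice of $\eta'$ we can join $\Phi_{j,1}$ to $0\oplus\omega_j$. Each of these extra paths moves each map by at most $\eta$. We have therefore joined $((\phi_j\otimes1)\oplus0)_j$ to $(0\oplus\omega_j)_j$ with error at most $6(d+1)\eta+\eta$ throughout.

\medskip\noindent\textbf{The return to $B$.}
The colors $(E_j,\rho_j,\omega_j)$ do not depend on the approximation we started from. Given a second $(\mG,\delta)$-approximation $(F_j',\psi_j',\phi_j')_j$, concatenation thus gives paths on $F_j\oplus E_j\oplus F_j'$ from $(\phi_j\otimes1)\oplus0\oplus0$ to $0\oplus0\oplus(\phi_j'\otimes1)$, with the same error bound.

Compose these paths with a map $\beta_n$ from \eqref{eq:absorb}. For large $n$ this adds at most $\eta$ to the error. Also for large $n$, Lemma \ref{lem:stable}(1) joins $\phi_j$ to $\beta_n\circ(\phi_j\otimes1)$ by a path within $\eta$ of $\phi_j$, and likewise for $\phi_j'$. Along these last paths the error is at most $\delta+(d+1)\eta$. So all errors are at most $6(d+1)\eta+2\eta<\eps$.
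\end{proof}

\begin{proposition}\label{prop:interval}
Let $d\geq1$, and let $A$ be a $C([0,1])$-algebra with $\dr(A\otimes\JS)\leq1$. Suppose that $\dr(A_t)\leq d$ for all $t$, and that $A_t$ is $\JS$-stable for a dense set of $t$. Then $\dr(A)\leq d$.
\end{proposition}
\begin{proof}
Fix $\mF$ and $\eps$, and take $\mG$ and $\delta$ from Proposition \ref{prop:homotopy}. Each $\pi_t$ has a $(\mG,\delta)$-approximation with $d+1$ colors. Lift its order zero maps to $A$. The lifted family induces a $(\mG,\delta)$-approximation of $\pi_s$ for all $s$ near $t$. By compactness and density there are $0=t_0<\dots<t_m=1$, with $A_{t_l}$ $\JS$-stable for $0<l<m$, and families $\mathcal S_1,\dots,\mathcal S_m$ of $d+1$ colors with values in $A$, such that $\mathcal S_l$ induces a $(\mG,\delta)$-approximation of $\pi_s$ for all $s\in[t_{l-1},t_l]$.

For $0<l<m$, the approximations of $\pi_{t_l}$ induced by $\mathcal S_l$ and $\mathcal S_{l+1}$ are $(\mF,\eps)$-homotopic. For each $j$, let $\psi_j\colon A\to F_j$ be the direct sum of all the c.p.c.\ maps out of $A$ that occur in color $j$ in these families and homotopies. Extend all the order zero maps to $F_j$ by zero, and write $\phi_j^{l}\colon F_j\to A$ for those of $\mathcal S_l$.

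The homotopy at $t_l$, together with $\phi_j^l$ and $\phi_j^{l+1}$, is an order zero map from $F_j$ into
\[\{(a,f,a')\in A\oplus C([0,1],A_{t_l})\oplus A:\ f(0)=a_{t_l},\ f(1)=a'_{t_l}\}.\]
The natural map from $C([0,1],A)$ to this algebra is onto: lift $f$, and correct the endpoints by an affine path in $\ker\pi_{t_l}$. So the homotopy lifts to a path $(\Phi_{j,r}^l)_{r\in[0,1]}$ of order zero maps $F_j\to A$ from $\phi_j^l$ to $\phi_j^{l+1}$.

The error on $\mF$ of $(F_j,\psi_j,\pi_s\circ\Phi^l_{j,r})_j$, as an approximation of $\pi_s$, is upper semicontinuous in $(r,s)$. It is less than $\eps$ on $[0,1]\times\{t_l\}$. Hence it is less than $\eps$ on $[0,1]\times J_l$ for a small closed interval $J_l\subseteq(0,1)$ with $t_l$ in its interior. We take the $J_l$ pairwise disjoint.

For $s\in[0,1]$ define $\Phi_{j,s}\colon F_j\to A$ by running affinely through the path $\Phi^l_j$ on $J_l$, and by $\Phi_{j,s}=\phi^l_j$ on the part of $[t_{l-1},t_l]$ outside these intervals. This gives order zero maps $\Phi_j\colon F_j\to C([0,1],A)$ such that $(F_j,\psi_j,\pi_s\circ\Phi_{j,s})_j$ is an $(\mF,\eps)$-approximation of $\pi_s$ for every $s$.

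Since $C([0,1])$ acts centrally, multiplication defines a $*$-homomorphism
\[\mu\colon C([0,1],A)=C([0,1])\otimes A\to A,\qquad\text{with}\quad\mu(f)_s=f(s)_s.\]
Norms in $A$ are computed fiberwise, so $(F_j,\psi_j,\mu\circ\Phi_j)_{j=0}^d$ is an $(\mF,\eps)$-approximation of $\id_A$.
\end{proof}

\begin{theorem}\label{thm:gluing}
Let $X$ be finite dimensional, and let $A$ be a $C(X)$-algebra with $\dr(A_x\otimes\JS)\leq1$ for all $x$. If all but countably many fibers are $\JS$-stable, then
\[\dr(A)\leq\max\Big\{1,\ \sup_{x\in X}\dr(A_x)\Big\}.\]
\end{theorem}
\begin{proof}
Let $d$ be the right hand side, which we may assume is finite. We take $X=[0,1]^k$ and induct on $k$, the case $k=0$ being trivial. By induction every slice has decomposition rank at most $d$. For all but countably many $t$, all fibers of the slice at $t$ are $\JS$-stable, so the slice is $\JS$-stable by Theorem \ref{thm:HRW}. By Theorem \ref{thm:reduction}, $\dr(A\otimes\JS)\leq1$. Now apply Proposition \ref{prop:interval}.
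\end{proof}

\section{Decomposition rank of virtually nilpotent groups}\label{sec:main}
We make two inductions on Hirsch length. The first uses the center and verifies the hypotheses of Theorem \ref{thm:gluing}. The second uses the lower central series and reduces the problem to virtually abelian groups.

The $\JS$-stability assertion below is close to known results. See \cite{EV} for twisted algebras of nilpotent groups and \cite{OpenAI} for a general criterion.

\begin{proposition}\label{prop:stabilized}
Let $G$ be finitely generated and virtually nilpotent, and let $A$ be a quotient of $C^*(G)$. Then $\dr(A\otimes\JS)\leq1$. If $A$ has no nonzero finite dimensional representation, then $A$ is $\JS$-stable.
\end{proposition}
\begin{proof}
If $h(G)=0$, then $A$ is finite dimensional and both statements are clear. Otherwise choose $N\nor G$ torsion free, nilpotent and of finite index, and apply Lemma \ref{lem:fibers} with $L=Z(N)$. Write $A_{[\gamma]}\cong M_{[G:H]}(B)$. If $A$ has no nonzero finite dimensional representation, then neither does $B$. By Theorems \ref{thm:reduction} and \ref{thm:HRW}, it therefore suffices to prove both statements for each such $B$.

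If $\ker\gamma$ is nontrivial, it is an infinite normal subgroup of $H$. Then $B$ is a quotient of $C^*(H/\ker\gamma)$ and $h(H/\ker\gamma)<h(G)$, so the induction hypothesis applies.

If $\gamma$ is faithful, apply parts (1) and (2) of Theorem \ref{thm:known} to $H$. They show that $B$ is a finite direct sum of matrix algebras and $\JS$-stable algebras of decomposition rank at most one. Both statements follow.
\end{proof}

\begin{proposition}\label{prop:abelian}
Let $G$ be finitely generated and virtually nilpotent, let $A$ be a quotient of $C^*(G)$, and let $d\geq1$. Suppose that every quotient of $A$ in which the image of $G$ is virtually abelian has decomposition rank at most $d$. Then $\dr(A)\leq d$.
\end{proposition}
\begin{proof}
We induct on $h(G)$. Choose $N\nor G$ torsion free, nilpotent and of finite index. If $N$ is abelian, the hypothesis applies to $A$ itself. Otherwise let $L$ be the last nontrivial term of the lower central series of $N$. Then $L$ is infinite, normal in $G$, and contained in $Z(N)\cap[N,N]$. Decompose $A$ over $\widehat L/G$ by Lemma \ref{lem:fibers}. By Proposition \ref{prop:stabilized}, every fiber satisfies $\dr(A_{[\gamma]}\otimes\JS)\leq1$.

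\medskip\noindent\textbf{Characters of infinite order.}
Write $A_{[\gamma]}\cong M_{[G:H]}(B)$. A unital $n$-dimensional representation of $B$, with $n\geq1$, would give a representation of $N$ in which $z\in L$ has determinant $\gamma(z)^n$. Since $L\leq[N,N]$, this would force $\gamma^n=1$. Hence $A_{[\gamma]}$ has no nonzero finite dimensional representation. By Proposition \ref{prop:stabilized} it is $\JS$-stable, and $\dr(A_{[\gamma]})\leq1$.

\medskip\noindent\textbf{Characters of finite order.}
If $\gamma^m=1$, then $A_{[\gamma]}$ is a quotient of $C^*(G/L^m)$, where $L^m=\{z^m:z\in L\}$. We have $h(G/L^m)<h(G)$, and the hypothesis on $A$ passes to its quotient $A_{[\gamma]}$. By induction, $\dr(A_{[\gamma]})\leq d$.

\medskip
The torus $\widehat L$ has only countably many elements of finite order. So Theorem \ref{thm:gluing} gives $\dr(A)\leq d$.
\end{proof}

\begin{theorem}\label{thm:quotients}
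Let $\pi$ be any unitary representation of a finitely generated virtually nilpotent group $G$, and let $A=C^*_\pi(G)$. If $A$ is not AF, then
\[\dr(A)=\dn(A)=\max\Big\{1,\ \sup_{n\geq1}\dim\Prim_n(A)\Big\}.\]
\end{theorem}
\begin{proof}
Call the right hand side $d$. Let $A^{(n)}$ be the largest quotient of $A$ all of whose irreducible representations have dimension at most $n$. When $A^{(n)}\neq0$, equation \eqref{eq:subhom} gives
\[\dr(A^{(n)})=\dn(A^{(n)})=\max_{k\leq n}\dim\Prim_k(A).\]
Since $A$ is not AF, it follows that $d\leq\dn(A)\leq\dr(A)$. A quotient of $A$ in which the image of $G$ is virtually abelian is subhomogeneous, so it is a quotient of some $A^{(n)}$. Hence $\dr(A)\leq d$ by Proposition \ref{prop:abelian}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a countable virtually nilpotent group. Then
\[\dr(C^*(G))=\dn(C^*(G))=b(G).\]
\end{theorem}
\begin{proof}
Proposition \ref{prop:lower}, with $\Lambda$ trivial, gives $b(G)\leq\dn(C^*(G))\leq\dr(C^*(G))$. It remains to show that $\dr(C^*(G))\leq b(G)$ when $b(G)$ is finite.

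Suppose first that $G$ is finitely generated. If $G$ is finite there is nothing to prove, so assume that $b(G)\geq1$. Whenever $G/K$ is virtually abelian, Theorem \ref{thm:known}(3) gives
\[\dr(C^*(G/K))=h(G/K)=b(G/K)\leq b(G).\]
So Proposition \ref{prop:abelian} applies to $A=C^*(G)$ with $d=b(G)$.

In general, let $N\leq G$ be nilpotent of finite index, and choose a finite set $S\subseteq N$ whose image spans $N^{\ab}\otimes\Q$. Write $G$ as an increasing union of finitely generated subgroups $G_i$ containing $S$. By \eqref{eq:malcev}, applied to $N\cap G_i\leq N$, we have $b(G_i)=b(G)$. Thus $C^*(G)$ is an inductive limit of the algebras $C^*(G_i)$, each of decomposition rank at most $b(G)$.
\end{proof}

\begin{corollary}\label{cor:twisted}
Let $G$ be finitely generated and virtually nilpotent, and let $\sigma$ be a $\T$-valued $2$-cocycle on $G$.
\begin{enumerate}
\item If $[\sigma]\in H^2(G,\T)$ has finite order, then $\dr(C^*(G,\sigma))=\dn(C^*(G,\sigma))=b(G)$.
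\item Otherwise $C^*(G,\sigma)$ is $\JS$-stable, and both dimensions equal $1$ unless it is AF.
\end{enumerate}
\end{corollary}
\begin{proof}
We pass to a central extension, as in \cite{EW}. The class $[\sigma]$ corresponds to a homomorphism $H_2(G,\Z)\to\T$. Its image $\Lambda$ is finitely generated because $G$ is finitely presented, and $\Lambda$ is finite exactly when $[\sigma]$ has finite order. By the universal coefficient theorem for group cohomology, we may assume that $\sigma$ takes values in $\Lambda$. The corresponding central extension $\widetilde G$ of $G$ by $\Lambda$ is finitely generated and virtually nilpotent, and $C^*(G,\sigma)$ is the quotient of $C^*(\widetilde G)$ by the relations $u_z=z1$, $z\in\Lambda$.

In case (1) we have $b(\widetilde G)=b(G)$, so Theorem \ref{thm:main} gives the upper bound. A torsion free nilpotent normal subgroup of finite index in $\widetilde G$ meets $\Lambda$ trivially, so Proposition \ref{prop:lower} gives the lower bound.

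If $C^*(G,\sigma)$ has a unital representation of finite dimension $n\geq1$, then taking determinants shows that $\sigma^n$ is a coboundary. So in case (2) there is no such representation, and Proposition \ref{prop:stabilized} applies.
\end{proof}

A class of infinite order can exist only if $h(G)\geq2$, since $H_2(G,\Z)$ is finite for virtually cyclic $G$. For finitely generated virtually abelian $G$ it follows that $\dn(C^*(G,\sigma))=h(G)$ precisely when $[\sigma]$ has finite order, as anticipated in \cite{GKM}.

\section{Questions and Comments}
The authors of \cite{EGM} ask whether finiteness of the two dimensions passes between a group and its finite index subgroups. For countable virtually nilpotent groups, Theorem \ref{thm:main} shows that even the values are unchanged. We end with two questions that our arguments leave open.

\begin{question}
Does $\dr(A)<\infty$ imply $\dr(A\otimes\JS)\leq1$ for every separable unital C*-algebra $A$?
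\end{question}
A positive answer would remove the hypothesis on $A_x\otimes\JS$ from Theorem \ref{thm:gluing}. In contrast with the nuclear dimension bound of \cite{OpenAI}, nuclearity alone cannot suffice here, because finite decomposition rank forces quasidiagonality \cite{KW}.

\begin{question}
Let $G$ be virtually polycyclic. Is $\dn(C^*(G))$ the largest first Betti number of a finite index subgroup of $G$?
\end{question}
This number is a lower bound, by Proposition \ref{prop:lower} applied to the virtually abelian quotients of $G$, and the nuclear dimension is finite by \cite{EW}. Our upper bound relies on $G$ acting on $\widehat L$ with finite orbits, which fails for general polycyclic groups. The analogous statement for decomposition rank is false, since $\dr(C^*(\Z^n\rtimes\Z))$ is infinite unless the group is virtually nilpotent (see the introduction of \cite{EW}).

\end{document}
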